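\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\proof{{\medskip\noindent {\bf Proof. }}}
\def\proofof#1{{\medskip\noindent {\bf Proof of #1. }}}
\def\qed{{\hfill $\square$ \bigskip}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\sL{{\cal L}}
\def\sS{{\cal S}}
\def\eps{\varepsilon}
\def\norm#1{\Vert #1\Vert}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Uniqueness for subelliptic martingale problems with H\"older
coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The martingale problem for a degenerate diffusion in $\R^d$ is
shown to be well posed if the diffusion coefficient is H\"older continuous
of order $\gamma$ and subelliptic of order $s$ with $\gamma+s>1$, and the
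drift is H\"older continuous of order greater than $1-2s$. No other
structure is required. Uniqueness can fail when $\gamma+s=1$.
\end{abstract}

\section{Introduction}

A diffusion is often specified only through its generator, and one must
then decide whether the generator determines the process. Let $\sigma$ be a
bounded function on $\R^d$ with values in the $d\times m$ matrices, let $b$
be a bounded vector field, put $a=\sigma\sigma^T$, and consider
\begin{equation}\label{defL}
\sL f(x)=\frac12\sum_{i,j=1}^d a_{ij}(x)D_{ij}f(x)+\sum_{i=1}^d b_i(x)D_if(x).
\end{equation}
A law $\P$ on $C([0,\infty);\R^d)$ solves the martingale problem for $\sL$
if $f(X_t)-\int_0^t\sL f(X_r)\,dr$ is a $\P$-martingale whenever
$f\in C_b^2$. The problem is well posed if there is exactly one solution
from each starting point. This amounts to weak existence and uniqueness in
law for
$$dX_t=\sigma(X_t)\,dW_t+b(X_t)\,dt.$$

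There are two classical uniqueness theorems. It\^o's allows $a$ to
degenerate in any way, but needs Lipschitz coefficients. That of Stroock
and Varadhan \cite{SV} needs only continuity of $a$, but $a$ must be
positive definite. Girsanov's example \cite{G} shows that one cannot drop
both requirements. This leaves the problem of finding a general condition
under which partial nondegeneracy makes up for a partial lack of smoothness.

In dimensions above one, the known answers for H\"older coefficients
prescribe the form of the degeneracy. In \cite{ABBP,BP1,FeP} the matrix $a$
degenerates at a given rate on the boundary of an orthant or half-space. In
\cite{Br,CM,M1,M2,P} it is positive definite on a fixed block of
coordinates, and the drift carries the noise to the others. The heat kernel
theory of \cite{BBLU} treats $\sum A_{ij}Z_iZ_j$, where the $Z_i$ are smooth
vector fields satisfying H\"ormander's condition and only the positive
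definite matrix $A$ is rough. In all of these works the directions in which
the noise acts are those of a smooth model. The results of
\cite{CJ,Fi,LL,RZ} allow general degeneracies, but for these they require a
weak derivative of $\sigma$, and they concern solutions whose densities obey
a priori bounds.

Here we give an answer that uses no model. Nondegeneracy is measured by a
single number. We call $a$ {\sl subelliptic of order} $s\in(0,1]$ on an open
set $U$ if for some constant $c$
\begin{equation}\label{sub}
\norm{f}_{H^s}^2\le c\int\big(|\sigma^T\nabla f|^2+f^2\big)\,dx,
\qquad f\in C_c^\infty(U),
\end{equation}
where $H^s=H^s(\R^d)$ is the $L^2$ Sobolev space. For smooth coefficients
this is the estimate studied by H\"ormander \cite{Ho} and by Fefferman and
Phong \cite{FPh}. It makes sense for any bounded $\sigma$, and the case
$s=1$ is ellipticity.

The arguments in the elliptic case compare $\sL$ with constant coefficient
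operators. These are of no use here, since freezing a degenerate matrix
destroys (\ref{sub}). Instead, when the time remaining is $h$, we smooth the
coefficients at the spatial scale $h^{1/(2s)}$. Composing the resulting
semigroups over dyadic $h$ gives an approximate solution of the backward
equation. We test the difference of two solutions against it, and find that
a norm of the difference is at most half of itself. This way of concluding
is due to Bass and Perkins \cite{BP2}, who used frozen Gaussian kernels and
the supremum norm. Our error term can be controlled in this way only in
$L^2$, so we must first show that every solution has square integrable
densities. For that we compare the solution with a more regular process over
short intervals, as in Fournier and Printems \cite{FoP} and Debussche and
Romito \cite{DR}. Coupling with Lipschitz approximations was also used for
weak uniqueness by Kulik and Scheutzow \cite{KuS}.

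Our main result is the following.

\begin{theorem}\label{main}
Let $\sigma$ and $b$ be bounded. Suppose that each point of $\R^d$ has a
neighborhood $U$, and numbers $s,\gamma,\beta\in(0,1]$ with
\begin{equation}\label{exps}
\gamma>1-s,\qquad \beta>1-2s,
\end{equation}
such that on $U$ the matrix $a$ is subelliptic of order $s$, $\sigma$ is
H\"older continuous of order $\gamma$, and $b$ is H\"older continuous of
order $\beta$. Then the martingale problem for $\sL$ is well posed.
\end{theorem}

The line $\gamma+s=1$ joins It\^o's theorem ($\gamma=1$, $s=0$) to that of
Stroock and Varadhan ($\gamma=0$, $s=1$). The condition on $\gamma$ is
sharp: for every $d\ge2$ and every interior point of this line there is an
example without uniqueness (Proposition \ref{sharp}). The condition on
$\beta$ is the one known for stable noise of index $2s$; see \cite{CZZ}. We
do not examine its sharpness.

\begin{corollary}\label{cor}
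(a) In Theorem \ref{main}, the H\"older condition on $\sigma$ may be
replaced by the condition that $a\in C^\alpha(U)$ for some
$\alpha\in(2-2s,2)$.

(b) Let $Z_1,\dots,Z_k$ be smooth vector fields whose brackets of length at
most $r$ span $\R^d$ at each point, and suppose
$\xi^Ta(x)\xi\ge\sum_j(Z_j(x)\cdot\xi)^2$ for all $x$ and $\xi$. If $\sigma$
and $b$ are bounded and locally H\"older continuous, of orders greater than
$1-1/r$ and $1-2/r$ respectively, then the martingale problem for $\sL$ is
well posed.
\end{corollary}

Part (b) applies to
$dX=\sum_jZ_j(X)\,dB^j+\tau(X)\,dW+b(X)\,dt$ with the $Z_j$ bounded and no
restriction on the rank or direction of the H\"older noise $\tau$. Theorem
\ref{main} also covers diffusions that have no smooth H\"ormander system
beneath them. For every $\gamma\in(0,1)$ we give an example in $\R^3$ whose
noise is tangent to a nowhere differentiable field of planes (Proposition
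\ref{rough}). On the other hand, (\ref{sub}) does not see smoothing that is
produced by the drift, and for a special structure a smaller exponent may
suffice. So the theorem does not contain the structured results cited above.

Section 2 has the analytic estimates, Section 3 the proof of Theorem
\ref{main}, and Section 4 the corollary and the examples. We write
$\norm{\cdot}_p$ for the norm of $L^p(\R^d)$ and $\sS$ for the Schwartz
class. Constants $c,c_1,\dots$ are positive and may vary from line to line.
They can depend on the coefficients and on the integrability exponents in
use, but not on $h$, $T$, $k$, $n$, the test function, or the solution.

\section{Some estimates}

In this section we assume the hypotheses of Theorem \ref{main} hold with
$U=\R^d$. By density (\ref{sub}) then holds for all $f\in H^1$. Set
$$\theta=\min(\gamma+s-1,\ \beta+2s-1)\in(0,1].$$
Fix an even smooth probability density $\varphi$ supported in the unit ball,
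and let $\varphi_\eps(x)=\eps^{-d}\varphi(x/\eps)$. To a time
$h\in(0,1]$ we attach the length $\eps=h^{1/(2s)}$. Then
\begin{equation}\label{scale}
\eps^{\gamma-1}h^{1/2}\le\eps^\theta,\qquad \eps^{\beta-1}h\le\eps^\theta.
\end{equation}
Define
$$\sigma^h=\big(\sigma*\varphi_\eps,\ \eps^\gamma I\big),\qquad
b^h=b*\varphi_\eps.$$
The matrix $\sigma^h$ has $m+d$ columns, and we give $\sigma$ the same
number by adding zeros. The H\"older conditions imply
\begin{equation}\label{moll}
|\sigma-\sigma^h|+\eps|\nabla\sigma^h|\le c\eps^\gamma,\qquad
|b-b^h|+\eps|\nabla b^h|\le c\eps^\beta.
\end{equation}
Because $\eps^\gamma|\xi|\le|(\sigma^h)^T\xi|$, it follows that
\begin{equation}\label{dom}
|\sigma^T\xi|\le c\,|(\sigma^h)^T\xi|,\qquad \xi\in\R^d.
\end{equation}

Let $\sL^h$ be the operator (\ref{defL}) built from $\sigma^h$ and $b^h$,
and let $P^h_t$ be its semigroup. The coefficients of $\sL^h$ and all their
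derivatives are bounded. Differentiating the stochastic flow shows in the
usual way that for $f\in\sS$ the function $u(t)=P_t^hf$ is smooth in $t$
with values in $\sS$, and that $\partial_tu=\sL^hu$. This justifies the
integrations by parts below. Put $V_l=\sum_i\sigma^h_{il}D_i$, and for a
vector valued function $w$ put $|Vw|^2=\sum_{l,k}(V_lw_k)^2$.

The first estimate involves only first derivatives of $\sigma^h$.
Computations of this kind appear in \cite{LL}.

\begin{proposition}\label{energy}
Let $2\le p<\infty$, $f\in\sS$, and $u(t)=P^h_tf$. Let $w$ be either $u$ or
$\nabla u$, and set
$$N(t)=\int|w|^p\,dx,\qquad Q(t)=\int|w|^{p-2}|Vw|^2\,dx.$$
Then
\begin{equation}\label{en}
N'(t)\le-\tfrac12Q(t)+c\,\eps^\theta h^{-1}N(t).
\end{equation}
\end{proposition}

\proof We have $\partial_tw=\sL^hw+R$. Here $R=0$ if $w=u$, while if
$w=\nabla u$,
$$R_k=\sum_{i,l}(D_k\sigma^h_{il})\,V_lw_i+\sum_i(D_kb^h_i)\,w_i.$$
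In both cases $|R|\le c\eps^{\gamma-1}|Vw|+c\eps^{\beta-1}|w|$. The Hessian
of $z\mapsto|z|^p$ is at least $p|z|^{p-2}I$, so $G=|w|^p$ satisfies
\begin{equation}\label{point}
\partial_tG\le\sL^hG-\frac p2|w|^{p-2}|Vw|^2+p|w|^{p-1}|R|.
\end{equation}
For any smooth vector field $v$,
$$\frac12\sum_{i,j}D_{ij}(v_iv_j)=\dv(v\dv v)
+\frac12\Big[\sum_{i,j}D_iv_j\,D_jv_i-(\dv v)^2\Big].$$
Move all derivatives in $\int\sL^hG$ onto the coefficients and apply this
identity to each column of $\sigma^h$. Then integrate the term
$G\dv(v\dv v)$ by parts once. By (\ref{moll}),
$$\int\sL^hG\,dx\le c\eps^{\gamma-1}\int|VG|\,dx
+c\big(\eps^{2\gamma-2}+\eps^{\beta-1}\big)N.$$
Now $|VG|\le p|w|^{p-1}|Vw|$, and
$\int|w|^{p-1}|Vw|\le(QN)^{1/2}$. Integrating (\ref{point}) therefore gives
\begin{align*}
N'&\le-Q+c\eps^{\gamma-1}(QN)^{1/2}
+c\big(\eps^{2\gamma-2}+\eps^{\beta-1}\big)N\\
&\le-\tfrac12Q+c\big(\eps^{2\gamma-2}+\eps^{\beta-1}\big)N,
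\end{align*}
and (\ref{en}) follows from (\ref{scale}).
\qed

Subellipticity is used only in part (b) of the next proposition, through a
version of Nash's argument \cite{N}.

\begin{proposition}\label{onestep}
Let $2\le p<\infty$ and $f\in\sS$.

(a) For $0\le t\le h$,
$$\norm{P^h_tf}_p\le e^{c\eps^\theta}\norm{f}_p,\qquad
\norm{\nabla P^h_tf}_p\le e^{c\eps^\theta}\norm{\nabla f}_p.$$

(b) $\norm{\nabla P^h_hf}_p\le c\eps^{-1}\norm{f}_p$.

(c) $\displaystyle\int_0^h\norm{(\sL-\sL^h)P^h_tf}_2\,dt
\le c\eps^{1+\theta}\norm{\nabla f}_2$.
\end{proposition}

\proof Part (a) is Gronwall's inequality applied to (\ref{en}). For the rest
of the proof let $u(t)=P_t^hf$, $w=\nabla u$, and $0\le t\le h$.

For (b) we may take $\norm{f}_p=1$. Let $g=|w|^{p/2-1}w$. Then $g\in H^1$,
$\norm{g}_2^2=N$, and $\norm{Vg}_2^2\le cQ$. By (\ref{sub}) and (\ref{dom}),
applied to each component,
$$\norm{g}_{H^s}^2\le c(Q+N).$$
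Recall the elementary inequality
$$|z-z'|^{p/2}\le c\,\big|\,|z|^{p/2-1}z-|z'|^{p/2-1}z'\big|.$$
With Plancherel's theorem it yields, for all $y\in\R^d$,
$$\norm{w(\cdot+y)-w}_p^p\le c\norm{g(\cdot+y)-g}_2^2\le c|y|^{2s}(Q+N).$$
For $\rho>0$ write $w=(w-w*\varphi_\rho)+u*\nabla\varphi_\rho$. Since
$\norm{u}_p\le c$ by (a), we get
$$N\le c_1\rho^{2s}(Q+N)+c_1\rho^{-p}.$$
If $N$ vanishes somewhere in $[0,h]$, then $N(h)=0$ by (\ref{en}). Otherwise
choose $\rho^p=2c_1/N$ to obtain $Q\ge c_2N^{1+2s/p}-N$. Inserting this in
(\ref{en}) shows that $J=N^{-2s/p}$ satisfies
$$J'\ge c_3-c_4h^{-1}J.$$
Hence $J(h)\ge ch$, that is, $N(h)\le ch^{-p/(2s)}=c\eps^{-p}$.

For (c) use the identity
$$\sigma\sigma^T-\sigma^h(\sigma^h)^T
=(\sigma-\sigma^h)\sigma^T+\sigma^h(\sigma-\sigma^h)^T.$$
Together with (\ref{moll}), and (\ref{dom}) applied to $\xi=\nabla D_iu$, it
gives
$$|(\sL-\sL^h)u|\le c\eps^\gamma|Vw|+c\eps^\beta|w|.$$
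By (\ref{en}) with $p=2$ and by (a),
$\int_0^h\norm{Vw}_2^2\,dt\le c\norm{\nabla f}_2^2$. By Cauchy--Schwarz the
integral in (c) is then at most
$c(\eps^\gamma h^{1/2}+\eps^\beta h)\norm{\nabla f}_2$. Now use
(\ref{scale}).
\qed

We next compose these semigroups. Given $T\in(0,1]$, let
$$h_k=2^{-k}T,\qquad \eps_k=h_k^{1/(2s)},\qquad t_k=T-h_k,\qquad k\ge0.$$
Thus $t_0=0$ and $t_k-t_{k-1}=h_k$. For every $\delta>0$ we have
$\sum_k\eps_k^\delta\le c(\delta)T^{\delta/(2s)}$. Given $f\in\sS$ and
$n\ge4$, define
\begin{equation}\label{chain}
g_n=f,\qquad g_{k-1}=P^{h_k}_{h_k}g_k,\qquad 1\le k\le n.
\end{equation}
The $g_k$ depend on $T$, $n$ and $f$, although the notation does not show it.

\begin{proposition}\label{many}
Let $2\le q\le p<\infty$, and suppose $\lambda=d(1/q-1/p)<1$.

(a) For $0\le k\le n$, $\norm{g_k}_p\le c\norm{f}_p$ and
$\norm{\nabla g_k}_p\le c\norm{\nabla f}_p$.

(b) For $0\le k\le n-2$,
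$$\norm{g_k}_p\le c\eps_k^{-\lambda}\norm{f}_q,\qquad
\norm{\nabla g_k}_p\le c\eps_k^{-1-\lambda}\norm{f}_q.$$
\end{proposition}

\proof Part (a) follows from Proposition \ref{onestep}(a), because
$\sum_k\eps_k^\theta\le c$. Let $k\le n-1$. The ratio $\eps_k/\eps_{k+1}$ is
constant, so Proposition \ref{onestep}(b) and part (a) give
$\norm{\nabla g_k}_q\le c\eps_k^{-1}\norm{f}_q$. By the Gagliardo--Nirenberg
inequality,
$$\norm{g_k}_p\le c\norm{g_k}_q^{1-\lambda}\norm{\nabla g_k}_q^\lambda
\le c\eps_k^{-\lambda}\norm{f}_q.$$
If $k\le n-2$, use this bound for $g_{k+1}$ and apply Proposition
\ref{onestep}(b) once more, now with exponent $p$.
\qed

\section{Proof of Theorem \ref{main}}

Until the last step of the proof we keep the assumptions of Section 2. A
solution will mean a solution of the martingale problem for $\sL$ with an
arbitrary initial law.

Let $\P$ be a solution. On an extension of the probability space there is a
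Brownian motion $W$ of dimension $m+d$ with
$dX=\sigma(X)\,dW+b(X)\,dt$; see \cite[Proposition 5.4.6]{KS}. Fix
$T\in(0,1]$. For $k\ge1$ let $Y^k$ be the strong solution of
$$dY=\sigma^{h_k}(Y)\,dW+b^{h_k}(Y)\,dt,\qquad t_{k-1}\le t\le t_k,\qquad
Y_{t_{k-1}}=X_{t_{k-1}},$$
and put $Y_k=Y^k_{t_k}$. The Markov property of $Y^k$ gives
\begin{equation}\label{markov}
\E F(Y_k)=\E\big[P^{h_k}_{h_k}F(X_{t_{k-1}})\big],\qquad F\in\sS.
\end{equation}

\begin{proposition}\label{couple}
For $1\le\ell<\infty$,
$\big(\E|X_{t_k}-Y_k|^\ell\big)^{1/\ell}\le c\eps_k^{1+\theta}$.
\end{proposition}

\proof We may suppose $\ell\ge2$. Write $h=h_k$, $\eps=\eps_k$, and
$\Delta(t)=\E|X_t-Y^k_t|^\ell$. By (\ref{moll}),
$$|\sigma(x)-\sigma^h(y)|\le c\eps^\gamma+c\eps^{\gamma-1}|x-y|,$$
and similarly for $b$ with $\beta$ in place of $\gamma$. The
Burkholder--Davis--Gundy and H\"older inequalities and (\ref{scale}) yield
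$$\Delta(t)\le c\eps^{(1+\theta)\ell}
+\frac ch\int_{t_{k-1}}^t\Delta(r)\,dr,\qquad t_{k-1}\le t\le t_k.$$
Gronwall's inequality finishes the proof.
\qed

Let $f\in\sS$ and let $g_k$ be as in (\ref{chain}). By (\ref{markov}),
$\E g_k(Y_k)=\E g_{k-1}(X_{t_{k-1}})$. So for $0\le j<n$,
\begin{equation}\label{tel}
\E f(X_{t_n})=\E g_j(X_{t_j})+\sum_{k=j+1}^ne_k,\qquad
e_k=\E\big[g_k(X_{t_k})-g_k(Y_k)\big].
\end{equation}
Choose a finite $p_0>\max(d,2)$ with $(1+\theta)(1-d/p_0)\ge1+\theta/2$.
Morrey's inequality says
$|g(x)-g(y)|\le c|x-y|^{1-d/p_0}\norm{\nabla g}_{p_0}$. With Proposition
\ref{couple} it gives
\begin{equation}\label{ek}
|e_k|\le c\eps_k^{1+\theta/2}\norm{\nabla g_k}_{p_0}.
\end{equation}
In particular, by Proposition \ref{many}(a), the last two terms $e_{n-1}$
and $e_n$ in (\ref{tel}) tend to $0$ as $n\to\infty$ with $f$ fixed. The
left side of (\ref{tel}) tends to $\E f(X_T)$, as the paths are continuous.

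\begin{proposition}\label{small}
Let $\P_1,\P_2$ be solutions with the same initial law, and let $\mu^i_t$ be
the law of $X_t$ under $\P_i$. Then $\mu_t^1-\mu_t^2\to0$ in total variation
as $t\to0$.
\end{proposition}

\proof By (\ref{ek}) and Proposition \ref{many}(b) with $p=q=p_0$,
\begin{equation}\label{sumek}
\sum_{k=1}^{n-2}|e_k|\le c\sum_k\eps_k^{\theta/2}\norm{f}_{p_0}
\le cT^{\theta/(4s)}\norm{f}_{p_0}.
\end{equation}
Take $j=0$ in (\ref{tel}). The term $\E g_0(X_0)$ is the same for both
solutions. Subtracting and letting $n\to\infty$,
$$|\mu^1_T(f)-\mu^2_T(f)|\le cT^{\theta/(4s)}\norm{f}_{p_0},\qquad f\in\sS.$$
By duality, the total variation of $\mu_T^1-\mu_T^2$ on any fixed ball tends
to $0$ with $T$. The laws $\mu_T^i$, $T\le1$, are tight, and the proposition
follows.
\qed

\begin{proposition}\label{dens}
There are constants $c$ and $K$ such that for every solution and every
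$T\in(0,1]$, the law of $X_T$ has a density with $L^2$ norm at most
$cT^{-K}$.
\end{proposition}

\proof Say that $p\in[2,\infty)$ is good if there are $c$ and $K$ such that,
for all solutions,
\begin{equation}\label{good}
|\E f(X_T)|\le cT^{-K}\norm{f}_p,\qquad f\in\sS,\quad 0<T\le1.
\end{equation}
We must show that $2$ is good. By Sobolev's inequality and Proposition
\ref{many},
$$\norm{g_0}_\infty\le c\big(\norm{g_0}_{p_0}+\norm{\nabla g_0}_{p_0}\big)
\le c\eps_0^{-1}\norm{f}_{p_0}.$$
So (\ref{tel}) with $j=0$ and (\ref{sumek}) show that $p_0$ is good.

Suppose $p>2$ is good. Put $\delta=\theta/(4d)$ and define $q$ by
$1/q=\min(1/p+\delta,1/2)$. We claim that $q$ is good. Since $\delta$ does
not depend on $p$, finitely many applications of the claim lead from $p_0$
to $2$.

Choose $\bar p\in(p,\infty)$ with $1/p-1/\bar p\le\delta$. Then
$d(1/q-1/\bar p)\le\theta/2$. Let $2\le k\le n-2$, and let $\Xi$ stand for
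either $X_{t_k}$ or $Y_k$. Both $t_{k-1}$ and $t_k$ are at least $T/2$. By
(\ref{good}), (\ref{markov}) and Proposition \ref{onestep}(a),
\begin{equation}\label{Xi}
|\E F(\Xi)|\le cT^{-K}\norm{F}_p
\end{equation}
for $F\in\sS$. By duality $\Xi$ has a density in $L^{p/(p-1)}$, and
(\ref{Xi}) holds for all Borel $F\in L^p$.

Let $G$ be the Hardy--Littlewood maximal function of $|\nabla g_k|$. We use
the pointwise bound
$$|g_k(x)-g_k(y)|\le c|x-y|\big(G(x)+G(y)\big),\qquad x,y\in\R^d,$$
which holds for every $C^1$ function; see \cite{Ha}. The maximal theorem and
Proposition \ref{many}(b) give
$\norm{G}_{\bar p}\le c\eps_k^{-1-\theta/2}\norm{f}_q$. Apply H\"older's
inequality with the exponent $\bar p/p>1$, then Proposition \ref{couple},
and then (\ref{Xi}) with $F=G^{\bar p/p}$. We obtain
\begin{align*}
\E\big[|X_{t_k}-Y_k|\,G(\Xi)\big]
&\le c\eps_k^{1+\theta}\big(\E\,G(\Xi)^{\bar p/p}\big)^{p/\bar p}\\
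&\le c\eps_k^{1+\theta}T^{-K}\norm{G}_{\bar p}
\le cT^{-K}\eps_k^{\theta/2}\norm{f}_q.
\end{align*}
Therefore $\sum_{k=2}^{n-2}|e_k|\le cT^{-K}\norm{f}_q$. Also, by
(\ref{good}) and Proposition \ref{many}(b),
$$|\E g_1(X_{t_1})|\le cT^{-K}\norm{g_1}_p
\le cT^{-K}\eps_1^{-1}\norm{f}_q.$$
Take $j=1$ in (\ref{tel}) and let $n\to\infty$. This proves (\ref{good}) for
$q$, with $K+1/(2s)$ in place of $K$.
\qed

The bound just proved blows up at time $0$. The next proposition deals with
solutions for which it does not.

\begin{proposition}\label{L2}
Let $\P_1,\P_2$ be solutions with the same initial law, and let $\tau>0$.
Suppose that under each of them $X_t$ has a density whose $L^2$ norm is
bounded on $[0,\tau]$. Then the two densities are equal for every
$t\le\tau$.
\end{proposition}

\proof Let $\nu_t$ be the difference of the densities, and write
$\nu_t(f)=\int f\nu_t\,dx$. For a constant $T_0\le1$ to be chosen, set
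$$\Theta=\sup_{t\le T_0\wedge\tau}\norm{\nu_t}_2<\infty.$$
Let $0<T\le T_0\wedge\tau$ and $f\in\sS$. Apply It\^o's formula to
$P^{h_k}_{t_k-t}g_k(X_t)$ on $[t_{k-1},t_k]$ under each solution, take
expectations, and subtract. The result is
$$\nu_{t_k}(g_k)-\nu_{t_{k-1}}(g_{k-1})
=\int_0^{h_k}\nu_{t_k-r}\big((\sL-\sL^{h_k})P^{h_k}_rg_k\big)\,dr.$$
By Proposition \ref{onestep}(c) the right side is bounded in absolute value
by $c\Theta\eps_k^{1+\theta}\norm{\nabla g_k}_2$. By Proposition \ref{many}
this is at most $c\Theta\eps_k^\theta\norm{f}_2$ when $k\le n-2$, and the
two remaining terms tend to $0$ as $n\to\infty$. Sum over $k$, use
$\nu_0=0$, and let $n\to\infty$:
$$|\nu_T(f)|\le c_1T_0^{\theta/(2s)}\,\Theta\,\norm{f}_2.$$
Choose $T_0$ so that $c_1T_0^{\theta/(2s)}\le1/2$. The supremum over $f$ and
$T$ gives $\Theta\le\Theta/2$, and so $\Theta=0$. The constant $T_0$ does
not depend on the solutions. We may therefore repeat the argument from the
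times $T_0,2T_0,\dots$ until $\tau$ is reached.
\qed

\proofof{Theorem \ref{main}} Suppose first that the hypotheses hold with
$U=\R^d$. Solutions exist because the coefficients are bounded and
continuous \cite[Theorem 6.1.7]{SV}. Let $\P_1,\P_2$ be solutions with the
same initial law, and let $\mu_t^i$ be their marginals.

Fix $T\in(0,1]$. For $0<t<T$ let $\pi=\mu^1_t\wedge\mu^2_t$, and let
$\kappa(t)$ be the total mass of $\pi$. By Proposition \ref{small},
$\kappa(t)\to1$ as $t\to0$. Take $t$ small enough that
$\kappa=\kappa(t)>0$. Let $\Q_i$ be the law of $(X_{t+r})_{r\ge0}$ under the
probability
$$\kappa^{-1}\frac{d\pi}{d\mu^i_t}(X_t)\,d\P_i.$$
The weight is bounded and depends only on $X_t$, so $\Q_1$ and $\Q_2$ are
solutions. Both have initial law $\pi/\kappa$. The marginal of $\Q_i$ at
time $r$ is at most $\kappa^{-1}\mu^i_{t+r}$. By Proposition \ref{dens}
these marginals have densities that are bounded in $L^2$ for
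$0\le r\le T-t$. By Proposition \ref{L2}, $\Q_1$ and $\Q_2$ have the same
marginal $\pi'$ at time $T-t$. Thus $\mu^1_T$ and $\mu^2_T$ both dominate
$\kappa\pi'$, a measure of mass $\kappa(t)$. Letting $t\to0$ we conclude
that $\mu^1_T=\mu^2_T$.

Restarting at the times $1,2,\dots$ extends this to all $T$. Equality of the
one-dimensional marginals of any two solutions, from every starting point,
implies uniqueness \cite[Section 6.2]{SV}.

Now consider the general case. By the localization theorem
\cite[Theorem 6.6.1]{SV}, it is enough to find, for each point $x_0$,
bounded coefficients that agree with $a$ and $b$ near $x_0$ and whose
martingale problem is well posed. Let $U$ be the neighborhood of $x_0$ given
in the theorem. Take $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and
$\chi=1$ near $x_0$, and set
$$\tilde\sigma=\big(\chi\sigma,\ (1-\chi)I\big),\qquad \tilde b=\chi b.$$
These are bounded and H\"older continuous on $\R^d$, of orders $\gamma$ and
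$\beta$. Near $x_0$ we have $\tilde\sigma\tilde\sigma^T=a$ and
$\tilde b=b$. For $f\in C_c^\infty(\R^d)$, applying (\ref{sub}) to $\chi f$
gives
$$\norm{f}_{H^s}^2\le2\norm{\chi f}_{H^s}^2+2\norm{(1-\chi)f}_{H^1}^2
\le c\int\big(|\tilde\sigma^T\nabla f|^2+f^2\big)\,dx.$$
So $\tilde\sigma$ and $\tilde b$ fall under the case already proved.
\qed

\section{Examples}

\proofof{Corollary \ref{cor}} (a) It suffices to show that $a^{1/2}$ is
H\"older continuous of order $\alpha/2$ near each point. After multiplying
$a$ by a nonnegative cutoff function we may suppose $a\in C^\alpha(\R^d)$
has compact support. Since $\varphi$ is even, $a_\eps=a*\varphi_\eps$
satisfies $|a-a_\eps|\le c\eps^\alpha$ and
$|\nabla^2a_\eps|\le c\eps^{\alpha-2}$.

We use two facts about nonnegative definite matrices. The first is the
operator norm inequality $\norm{A^{1/2}-B^{1/2}}\le\norm{A-B}^{1/2}$
\cite[Theorem X.1.1]{Bh}. The second is that a nonnegative definite matrix
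function on $\R^d$ with second derivatives bounded by $M$ has a square root
with Lipschitz constant at most $cM^{1/2}$ \cite[Theorem 5.2.3]{SV}. They
give
$$|a^{1/2}(x)-a^{1/2}(y)|\le c\eps^{\alpha/2}+c\eps^{\alpha/2-1}|x-y|,$$
and we take $\eps=|x-y|$.

(b) H\"ormander \cite{Ho} proved that for every $s<1/r$ and every bounded
open set $U$,
$$\norm{f}_{H^s}^2\le c\Big(\sum_j\norm{Z_j\cdot\nabla f}_2^2
+\norm{f}_2^2\Big),\qquad f\in C_c^\infty(U).$$
This implies (\ref{sub}), and (\ref{exps}) holds if $s$ is close enough to
$1/r$.
\qed

We turn to sharpness. The equation below is the familiar multidimensional
form of Girsanov's example. What has to be checked is that it lies exactly
on the critical line.

\begin{proposition}\label{sharp}
Let $d\ge2$, $0<s<1$, and $\gamma=1-s$. Let
$\sigma(x)=(1\wedge|x|)^\gamma I$ and $b=0$. Then $\sigma$ is H\"older
continuous of order $\gamma$, and $a$ is subelliptic of order $s$ near every
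point, but the martingale problem started at $0$ has more than one solution.
\end{proposition}

\proof The H\"older continuity is clear, and $a$ is elliptic away from $0$.
Let $f$ be smooth and supported in the unit ball. The square of its $H^s$
seminorm is a constant times
$$\int\!\!\int\frac{|f(x+y)-f(x)|^2}{|y|^{d+2s}}\,dy\,dx.$$
Where $|y|\le|x|/2$, bound the numerator by
$|y|^2\int_0^1|\nabla f(x+ty)|^2\,dt$ and substitute $z=x+ty$. As
$|y|\le|z|$ there, this region contributes at most
$c\int|z|^{2\gamma}|\nabla f(z)|^2\,dz$. Where $|y|>|x|/2$ we also have
$|y|>|x+y|/3$. Bounding the numerator by $2f(x)^2+2f(x+y)^2$, we see that
this region contributes at most $c\int|x|^{2\gamma-2}f^2\,dx$. Since
$d+2\gamma-2>0$, Hardy's inequality
$$\int|x|^{2\gamma-2}f^2\,dx\le\frac4{(d+2\gamma-2)^2}
\int|x|^{2\gamma}|\nabla f|^2\,dx$$
completes the proof of (\ref{sub}).

One solution is $X\equiv0$. For another, let $B$ be a Brownian motion in
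$\R^d$ started at $0$, and let $A_t=\int_0^t(1\wedge|B_r|)^{-2\gamma}\,dr$.
This is finite, because $\E|B_r|^{-2\gamma}=cr^{-\gamma}$, and $A_t\ge t$.
The time change $X_t=B_{A^{-1}(t)}$ is a nonconstant solution.
\qed

This $\sigma$ is also H\"older continuous of every order below $1-s$. So
uniqueness can fail for each pair $(\gamma,s)$ in $(0,1)^2$ with
$\gamma+s\le1$.

In our last example the roughness of $\sigma$ is itself the source of
subellipticity. Fix $\gamma\in(0,1)$ and consider the Weierstrass function
$$F(x)=\sum_{n=0}^\infty\Lambda^{-n\gamma}\cos(\Lambda^nx),$$
which is bounded and H\"older continuous of order $\gamma$. Here $\Lambda>1$
is chosen so large that
$2\pi/(\Lambda^{1-\gamma}-1)+1/(\Lambda^\gamma-1)\le1/2$. On $\R^3$ let
$$Z_1=(1,0,0)^T,\qquad Z_2=(0,1,F(x_1))^T.$$

\begin{proposition}\label{rough}
Let $A$ be a bounded function from $\R^3$ to the invertible $2\times2$
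matrices that is H\"older continuous of order $\gamma$. Let
$\sigma=(Z_1,Z_2)A$, and let $b$ be bounded and H\"older continuous of any
positive order. Then the martingale problem for $\sL$ is well posed.
\end{proposition}

\proof Put $s=1/(1+\gamma)$. Then $\gamma+s=1+\gamma^2/(1+\gamma)>1$ and
$s>1/2$, so (\ref{exps}) holds. It remains to prove (\ref{sub}), and as $A$
is continuous and invertible we may take it to be the identity.

Let $I$ be an interval of length $\rho_n=2\pi\Lambda^{-n}$. On $I$ the $n$th
term of $F$ runs through one full period. The sum of the earlier terms is
within $2\pi\Lambda^{-n\gamma}/(\Lambda^{1-\gamma}-1)$ of a constant, and the
sum of the later ones is bounded by $\Lambda^{-n\gamma}/(\Lambda^\gamma-1)$.
By the choice of $\Lambda$,
\begin{equation}\label{osc}
\frac1{|I|}\int_I|F-y|^2\,dx\ge c\rho_n^{2\gamma},\qquad y\in\R.
\end{equation}

Let $f\in C_c^\infty(\R^3)$. Take its Fourier transform in $(x_2,x_3)$, with
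dual variables $(\eta,\zeta)$, and call the resulting function of the first
variable $g$. Set $v=\eta+\zeta F$. We claim that for $|\zeta|\ge1$,
\begin{equation}\label{fibre}
|\zeta|^{2s}\int|g|^2\le c\int\big(|g'|^2+v^2|g|^2\big).
\end{equation}
Choose $\rho=\rho_n$ with
$1\le|\zeta|\rho^{1+\gamma}\le\Lambda^{1+\gamma}$, and let $I$ have length
$\rho$. The oscillation of $v$ on $I$ is at most $c_1/\rho$, and by
(\ref{osc}) the mean of $v^2$ over $I$ is at least $c\rho^{-2}$. Let
$\omega=v^2\wedge\rho^{-2}$. If $\sup_I|v|\ge(c_1+1)/\rho$, then
$\omega=\rho^{-2}$ on $I$. If not, then $\omega\ge v^2/(c_1+1)^2$ on $I$. In
either case the mean $\bar\omega$ of $\omega$ over $I$ lies between
$c\rho^{-2}$ and $\rho^{-2}$. For $x,y\in I$,
$$|g(y)|^2\le2|g(x)|^2+2\rho\int_I|g'|^2.$$
Multiply by $\omega(x)$, average over $x\in I$, and integrate over $y\in I$
to get
$$\bar\omega\int_I|g|^2\le2\int_I\big(v^2|g|^2+|g'|^2\big).$$
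Since $\rho^{-2}\ge c|\zeta|^{2s}$, summing over a partition of $\R$ into
such intervals proves (\ref{fibre}).

Finally, $|\eta|\le|v|+c|\zeta|$, so
$|\eta|^{2s}\le c(1+v^2+|\zeta|^{2s})$. Hence for all $\eta$ and $\zeta$,
$$\int\Big(|g'|^2+\big(1+|\eta|^{2s}+|\zeta|^{2s}\big)|g|^2\Big)
\le c\int\big(|g'|^2+(1+v^2)|g|^2\big).$$
Integrating in $(\eta,\zeta)$ and using Plancherel's theorem gives
(\ref{sub}).
\qed

By (\ref{osc}), $F$ is nowhere differentiable. The only $C^1$ vector fields
in the range of $\sigma$ are therefore multiples of $Z_1$, and Corollary
\ref{cor}(b) does not apply to this example.

\end{document}
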